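# Isometric embeddings into simple groups with strong finiteness properties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finitely generated group embeds isometrically in a simple group of type $FP_\infty$. If the word problem is solvable, the simple group can be taken to have type $F_\infty$. Every finitely generated, recursively presented group embeds isometrically in a group of type $F_\infty$ without non-trivial finite quotients.

**AMS Classification** 20E32, 20F65; 20J05, 20F10

**Keywords** Simple groups, isometric embeddings, finiteness properties

## 0 Introduction

How much can one demand of a group containing a given finitely generated group $G$, if the word metric of $G$ is to be left undisturbed? Bridson [B, Theorem A] embedded $G$ quasi-isometrically in a group without non-trivial finite quotients, in a way that retains properties such as finite presentability and type $F_n$. He also raised the possibility of making the larger group simple. We shall make it simple, make the embedding isometric, and obtain finiteness properties that $G$ need not have.

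We say that $G$ *embeds isometrically* in a group of a certain kind if, for every finite generating set $\mathcal A$ of $G$, there is such a group $\widehat G\supset G$ with a finite generating set whose word metric restricts to $d_{\mathcal A}$.

**Theorem A** *Every finitely generated group embeds isometrically in a simple group of type $FP_\infty$.*

There are two closest precedents. Belk and Zaremsky [BZ] embed every finitely generated group quasi-isometrically in a finitely generated simple group. Bartholdi and Mikhailov [BM], extending work of Leary [L] and OpenAI [O3], embed every countable group in a group of type $FP_\infty$, with no assertion of simplicity or of metric control. As far as I know, Theorem A is new even if one ignores the metric. It implies that every countable group lies in a simple group of type $FP_\infty$, and hence that there are continuum many such simple groups.

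A finitely generated subgroup of a finitely presented simple group has solvable word problem [BHi]. This is the only obstruction to replacing $FP_\infty$ by $F_\infty$.

**Theorem B** *Every finitely generated group with solvable word problem embeds isometrically in a simple group of type $F_\infty$.*

The existence of an abstract embedding is the strong form of the Boone–Higman conjecture, recently proved by OpenAI [O1], [O2]. What Theorem B adds is the geometry. Its proof uses one result of the preprint [O2], stated in (6.2). Theorems A and C do not depend on that result.

**Theorem C** *Every finitely generated, recursively presented group embeds isometrically in a group of type $F_\infty$ that has no non-trivial finite quotients.*

Here too the hypothesis is necessary. Ol'shanskii [Ol] obtained quasi-isometric embeddings in finitely presented groups, and [O3] gives abstract embeddings in a group of type $F_\infty$. Theorems A and C strengthen Bridson's theorem for all of the classes $F_n$ and $FP_n$. Unlike his construction, ours does not control dimension or Dehn functions.

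The proofs combine three constructions. The first is an explicit group $E(H)$ of type $FP_\infty$ that contains $H$ isometrically. The second is a highly transitive action with stabilizers of type $FP_\infty$, which requires no computability hypothesis. The third takes a subgroup of such a permutation group, however distorted, and makes it a Lipschitz retract of a simple group. The idea of improving finiteness properties by means of a finite system of commuting copies of a group comes from [BM], [O2] and [O3], and has its roots in [BDH]. More specific debts are recorded where they arise.

Section 1 contains the homological tools. The group $E(H)$ is built in Sections 2 and 3, and the highly transitive action in Section 4. Theorem A is proved in Section 5, and Theorems B and C in Section 6.

## 1 Finiteness properties and commuting homomorphisms

Type $FP_1$ is finite generation. For $2\le n\le\infty$, type $F_n$ is equivalent to type $FP_n$ together with finite presentability. These properties are commensurability invariants, and are preserved by extensions and by finite graphs of groups.

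Throughout, $Q$ is the set of dyadic rationals in $(0,1)$ and $F$ is Thompson's group. It has type $F_\infty$ and solvable word problem, and it acts computably on $Q$, preserving the order. It is transitive on the subsets of each finite size $k$, with stabilizers isomorphic to $F^{k+1}$. See [Br], [CFP].

**1.1 Brown's Criterion** [Br, Proposition 1.1] *Suppose that $\Gamma$ acts, with finitely many orbits of cells, on a complex whose reduced homology vanishes below degree $n$. If all cell stabilizers have type $FP_n$, then so does $\Gamma$.*

**1.2 Definition** Fix $n\ge1$. For each group $K$ of type $FP_n$, choose a free resolution $P$ of $\mathbb Z$ that has $P_0=\mathbb ZK$ and is finitely generated in degrees at most $n$. Put $Z(K)=\ker(P_n\to P_{n-1})$.

Call an additive map $Z(K)\to Z(K')$ *small* if its image lies in a finitely generated submodule. The additive maps modulo the small ones form a left $\mathbb ZK'$-module. A homomorphism $\phi\colon K\to K'$ lifts to a $\phi$-equivariant, augmentation-preserving chain map $\phi_\#$. We write $[\phi]$ for the class of its restriction to $Z(K)$.

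The following lemma adapts [BM, Sections 2, 5 and 6] to homomorphisms between different groups.

**1.3 Lemma** *Let all the groups mentioned have type $FP_n$.*

1. *$[\phi]$ is independent of the lift. Integral linear relations between such classes are preserved by composition with a homomorphism on either side, and do not depend on the resolutions.*
2. *$K$ has type $FP_{n+1}$ if and only if $[\mathrm{id}_K]=0$.*
3. *$[c\phi c^{-1}]=c[\phi]$ for $c\in K'$.*
4. *If $\phi_1,\phi_2\colon K\to K'$ have commuting images, their pointwise product has class $[\phi_1]+[\phi_2]$.*
5. *Let $K$ act without inversions on a contractible complex, with finitely many orbits of cells and with stabilizers of type $FP_n$. If the restriction of $\phi$ to every vertex stabilizer has class $0$, then $[\phi]=0$.*

**Proof** An equivariant map carries a finitely generated module into a finitely generated module. Two lifts differ on $Z(K)$ by $\partial h$, where $h$ is equivariant and defined on $P_n$, so their difference is small. For the same reason, composing a small map with a lift gives a small map. A change of resolution is a lift of the identity. This proves (1). Part (2) says that $FP_{n+1}$ is equivalent to finite generation of $Z(K)$, which is standard. For (3), note that $c\phi_\#$ lifts $c\phi c^{-1}$.

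For (4), let $\pi_1,\pi_2$ be the endomorphisms of $K\times K$ that project onto the factors. By (1), it suffices to prove that $[\mathrm{id}]=[\pi_1]+[\pi_2]$. Use the resolution $P\otimes P$ and the chain map
$$\theta(x\otimes y)=x\otimes y-x\otimes\varepsilon(y)1-\varepsilon(x)1\otimes y,$$
where the augmentation $\varepsilon$ is zero in positive degrees. Let $M$ be the sum of the $P_i\otimes P_{n+1-i}$ with $1\le i\le n$. It is finitely generated, and $\theta$ is the identity on it. If $x\otimes y\in P_{n+1}\otimes P_0$, then $\theta(x\otimes y)=x\otimes\partial u$ for some $u\in P_1$, and this has boundary $\pm\partial(\partial x\otimes u)\in\partial M$. The same holds for $P_0\otimes P_{n+1}$. Every $n$-cycle is a boundary, so $\theta$ maps $Z(K\times K)$ into $\partial M$.

For (5), resolve the cellular chain modules and take iterated mapping cones. This gives a free resolution of $\mathbb Z$ whose term of degree $m$ is
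$$\bigoplus_\sigma \mathbb ZK\otimes_{K_\sigma}P_{m-\dim\sigma}(K_\sigma),$$
summed over orbit representatives. The summands belonging to a vertex form a subcomplex, and in degree $n+1$ all the other summands are finitely generated. So $Z(K)$ is generated by a finite set together with the images of finitely many $Z(K_v)$. By hypothesis, $\phi_\#$ carries all of these into a finitely generated submodule. ∎

## 2 A non-positively curved complex of groups

**2.1 The construction** Fix a finite connected bipartite graph $\Theta$ of girth at least 8, with all valences at least 3, whose two colour classes differ in size by one. For example, delete a vertex from the incidence graph of a generalized quadrangle of order $(3,3)$. Let $\mathrm{St}(p)$ denote the set of edges at a vertex $p$.

Given a group $K$, let $K_p$ be the group of functions $\mathrm{St}(p)\to K$. For each edge $e$ let $K_e=K\times K$. If $e\in\mathrm{St}(p)$, embed $K_e$ in $K_p$ by sending $(a,b)$ to the function with value $a$ at $e$ and $b$ elsewhere. Embed $K$ diagonally in every $K_e$. Since valences are at least 3,
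$$K_e\cap K_{e'}=K\quad\text{in }K_p\qquad(e\ne e').$$
Let $D_0(K)$ be the direct limit of this system. Put $\lambda_e(k)=(k,1)\in K_e$, and define
$$D(K)=\langle D_0(K),\ t_e\mid t_ekt_e^{-1}=\lambda_e(k)\ \ (k\in K,\ e\text{ an edge})\rangle .$$
Equivalently, $D(K)$ is obtained from $K$ by adding the generators $t_e$ and, for each vertex $p$, the relations
$$[t_ext_e^{-1},\,t_{e'}yt_{e'}^{-1}]=1\quad(e\ne e'\in\mathrm{St}(p)),\qquad x=\prod_{e\in \mathrm{St}(p)}t_ext_e^{-1}.\tag{$*$}$$
It suffices to let $x$ and $y$ run over a generating set of $K$.

The group $D_0(K)$ is a variant of the one in [BM, Section 4]. Our use of unequal colour classes recalls Greechie's lattices without states [G].

**2.2 The development** The groups $K$, $K_e$, $K_p$ form a simple complex of groups over the cone on the barycentric subdivision of $\Theta$. Make each triangle Euclidean, with angles $\pi/6$ at the cone point, $\pi/2$ at the midpoint of $e$, and $\pi/3$ at $p$.

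In the local developments, the link of the cone point has girth at least 16, and the link of a midpoint is complete bipartite. The link at $p$ is the incidence graph of the cosets of $K$ and of the $K_e$ in $K_p$. It has girth at least 6 because $K_e\cap K_{e'}=K$. So the link condition holds. By [BH, II.12.28], the local groups inject into $D_0(K)$ and the development $X$ is contractible. In particular $D(K)$ is an HNN extension of $D_0(K)$, and contains $K$.

Let $\Omega\subset X$ be the graph with vertices $hK_p$ and edges $hK_e$. We call $p$ or $e$ the *type* of such a cell. Each coset $hK$ determines a copy $h\Theta\subset\Omega$ of $\Theta$, called a *sheet*, and $X$ is obtained from $\Omega$ by coning off the sheets. We give $X$ the corresponding triangulation.

A *circuit* is a closed edge path $p_0,e_1,p_1,\dots,e_m,p_m=p_0$ in $\Theta$, with labels $g_i\in K_{p_i}$. Its *product* is $g_0\cdots g_m\in D_0(K)$. A subpath $e_i\dots e_j$ is *removable* if both of the following hold:

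- it is a backtrack of length two, or an immersed path that is not a geodesic in $\Theta$;
- there exist $a_l\in K_{e_l}$, for $i\le l\le j$, such that $g_l=a_la_{l+1}^{-1}$ whenever $i\le l<j$.

**2.3 Lemma** *Consider a circuit with product $1$.*

1. *If $m>0$, it has a removable subpath.*
2. *For each $e\in \mathrm{St}(p_0)$ there exist $s_i\in \mathrm{St}(p_i)$, with $s_0=s_m=e$, such that $g_0(s_0)\cdots g_m(s_m)=1$ in $K$.*

**Proof** Put $h_i=g_0\cdots g_i$. The edges $h_{i-1}K_{e_i}$ form a loop in $\Omega$, which bounds a reduced van Kampen diagram over $X$, with basepoint $x_0$ say. The link of each interior vertex maps to an immersed loop in a link of $X$. Merge the triangles around each cone point into a single face. In the resulting diagram $\Delta$, each face is bounded by an immersed loop in a sheet, so it has at least 8 sides. Each interior vertex has valence at least 3.

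Greendlinger's lemma for $C(6)$ diagrams [MW, Theorem 9.4] shows that, unless $\Delta$ is a point, it has one of the following:

- a *spur*: a vertex of valence one other than $x_0$;
- a *shell*: a face with boundary $\alpha\alpha'$, where $|\alpha'|\le3$ and $\alpha$ is a subpath of $\partial\Delta$ whose inner vertices have valence two and differ from $x_0$.

In the second case $|\alpha|\ge5$.

(1) A spur or shell gives a subpath $e_i\dots e_j$ of the required shape whose lift lies in one sheet $h\Theta$. Thus $h=h_{l-1}a_l$ with $a_l\in K_{e_l}$, and so $g_l=a_la_{l+1}^{-1}$.

(2) We first assign to each vertex $x$ of $\Delta$, of type $p$ say, an element $s(x)\in\mathrm{St}(p)$. We require that $s(x_0)=e$ and that, for each edge $xy$ of type $e'$,
$$s(x)=e'\iff s(y)=e'.$$
Remove a spur, or a shell together with the interior of $\alpha$, and define $s$ on the remaining diagram by induction. The extension over a spur is immediate. In the case of a shell, the two edges at each inner vertex of $\alpha$ have different types. If an endpoint of $\alpha$ has been assigned the type of the adjacent edge of $\alpha$, give the neighbouring inner vertex the same value. At every other inner vertex choose a value different from both incident types. This completes the assignment.

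Each vertex $x$ maps to a coset $C_x$ of some $K_p$. Let $T_x$ be the quotient of $C_x$ by the kernel of evaluation at $s(x)$. Then $K$ acts freely and transitively on $T_x$ from the right.

An edge $xy$ maps to a coset $C\subset C_x\cap C_y$ of some $K_{e'}$. The evaluations at $s(x)$ and $s(y)$ restrict to the same epimorphism $K_{e'}\to K$. Hence the maps from $C$ induce an equivariant bijection $T_x\to T_y$. Around a face belonging to the sheet $h\Theta$, these bijections preserve the class of $h$, so their composite is the identity. Since $\Delta$ is simply connected, the composite around $\partial\Delta$ is also the identity.

Let $s_i$ be the value of $s$ at the $i$-th boundary vertex. Following the classes of $1,h_0,\dots,h_m$ around the boundary, we see that this composite takes $[1]\,g_0(s_0)\cdots g_m(s_m)$ to $[h_m]=[1]$. This proves (2). ∎

**2.4 Proposition**

1. *If a word in the $t_e^{\pm1}$ and elements of $K$ represents $k\in K$, then $k$ is the product of a subsequence of its $K$-letters.*
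2. *There is a procedure, independent of $K$ and using only group operations and equality tests in $K$, that decides whether such a word is trivial in $D(K)$.*
3. *If $K\subset K'$, then $D(K)\to D(K')$ is injective.*
4. *If $K$ has type $FP_n$, where $n\geq1$, then $D(K)$ has type $FP_{n+1}$.*

**Proof** By inserting trivial labels, any product of elements of the groups $K_p$ can be written as the product of a circuit. So 2.3(2) has the following consequence.

(†) If $g_1\cdots g_m=g$, where each $g_i$ and $g$ lies in one of the groups $K_p$, then every value of the function $g$ has the form $g_1(s_1)\cdots g_m(s_m)$.

(1) Allow letters $\lambda_e(k)$ as well, and say that both $k$ and $\lambda_e(k)$ have *content* $k$. Every value of such a letter is either its content or $1$. By (†), if a word without stable letters represents $k$ or $\lambda_e(k)$, then $k$ is the product of a subsequence of the contents. If stable letters are present, Britton's Lemma supplies a subword $t_ewt_e^{-1}$ or $t_e^{-1}wt_e$ that can be replaced by a single letter. The content of this letter is the product of a subsequence of the contents of $w$. Now induct on the number of stable letters.

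(2) We first test whether a subpath of a circuit is removable. For a backtrack the condition is $g_i\in K_{e_i}$. For an immersed path, multiply all the $a_l$ on the right by a common element of $K$ so that $a_{i+1}=(y,1)$. If $e$ is a third edge at $p_i$, then necessarily $y=g_i(e_{i+1})^{-1}g_i(e)$. The equations now determine every $a_l$, and it remains to test whether $a_l\in K_{e_l}$.

A removable subpath can be replaced by a geodesic with trivial inner labels, provided that we change the labels at its ends to $g_{i-1}a_i$ and $a_j^{-1}g_j$. (These two are multiplied together if the geodesic has length zero.) This shortens the circuit without changing its product. By 2.3(1), we can therefore decide triviality in $D_0(K)$.

If a given product lies in $K$ or in $\lambda_e(K)$, then (†) provides a finite list of candidates for it, and each candidate can be tested. We can therefore perform Britton reductions, which proves (2).

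(3) On a word with letters in $K$, the procedure runs identically in $K$ and in $K'$.

(4) By (1.1), $D_0(K)$ and $D(K)$ have type $FP_n$. Let $\iota\colon K\to D(K)$ be the inclusion. By 1.3(4), $[\iota]=\sum_{e\in \mathrm{St}(p)}[\lambda_e]$ for every vertex $p$. Summing over the two colour classes, of sizes $N$ and $N+1$, gives
$$N[\iota]=\sum_e[\lambda_e]=(N+1)[\iota].$$
So $[\iota]=0$, and $[\lambda_e]=t_e[\iota]=0$. By 1.3(4) again, each inclusion $K_p\to D(K)$ has class $0$, and so do its restrictions. Applying 1.3(5) to $X$ shows that $D_0(K)\to D(K)$ has class $0$. Applying it to the Bass–Serre tree then gives $[\mathrm{id}_{D(K)}]=0$. ∎

## 3 Isometric embeddings into groups of type $FP_\infty$

Each application of $D$ gains one degree of finiteness. We shall apply it once for each dyadic rational, and use $F$ to recover finite generation.

Let $H$ be a group with finite generating set $\mathcal A$. For finite $I\subset Q$ define $H^\emptyset=H$ and $H^I=D(H^{I\smallsetminus\{q\}})$, where $q=\max I$. Denote the new stable letters by $t_{e,q}$, and say that they have *level* $q$. The elements of $\mathcal A$ have level $0$. Thus $H^I$ is defined by the relations of $H$ together with the relations $(*)$ for each $q\in I$, in which $x,y$ range over the generators of level less than $q$.

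By 2.4(3) and induction on $|J|$, the natural map $H^I\to H^J$ is injective whenever $I\subset J$. Let $H^Q$ be the union of these groups. The group $F$ acts on $H^Q$ by fixing $H$ and permuting the levels. Define
$$E(H)=H^Q\rtimes F.$$

**3.1 Theorem** *The group $E(H)$ has type $FP_\infty$. It is generated by $\mathcal A$, the $t_{e,1/2}$ and two generators of $F$, and for these generators $H\hookrightarrow E(H)$ is isometric. If $H$ is finitely presented, then so is $E(H)$. If $H$ has solvable word problem, then so does $E(H)$.*

The main point is that each degree of a resolution involves only boundedly many levels at a time. We need some language to express this.

Let $J$ be a finite set, and let $(K^I)_{I\subset J}$ be a family of groups with $K^I\subset K^{I'}$ for $I\subset I'$. A *module* over this family consists of $\mathbb ZK^I$-modules $M^I$ and compatible equivariant maps $M^I\to M^{I'}$. Exactness is tested separately for each $I$. The *free module on a generator with support $S$* is $\mathbb ZK^I$ when $I\supset S$, and $0$ otherwise. It represents the functor $M\mapsto M^S$, so it is projective. Direct sums of such modules will be called free.

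Write $w(M)\le c$ if $M$, placed in degree $0$, is quasi-isomorphic to a complex of free modules whose generators of degree $d$ have supports of size at most $2d+c$. Such a complex is bounded below, and for $c\le1$ it is a free resolution. For an exact sequence $0\to A\to B\to C\to0$, mapping cones give
$$\begin{aligned}w(B)&\le\max\{w(A),w(C)\},\\ w(C)&\le\max\{w(B),w(A)-2\},\\ w(A)&\le\max\{w(B),w(C)+2\}.\end{aligned}$$

**3.2 Lemma** *For each finite $J\subset Q$, the augmentation ideal of the family $(H^I)_{I\subset J}$ has $w\le1$. Hence $\mathbb Z$ has a free resolution $P$ with one generator in degree $0$, of empty support, and with supports of size at most $2d-1$ in each degree $d\ge1$.*

**Proof** The case $J=\emptyset$ is clear. Assume the lemma for $J$, and let $q$ be larger than every element of $J$. Write $K$ for the family $(H^I)_{I\subset J}$. Applying (2.1) for each $I$ gives families $D$, $D_0$, $K_p$, $K_e$ and $L_e=\lambda_e(K)$, all indexed by the subsets of $J$.

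For any one of these families $L$, let $\mathfrak a_L=\ker(\mathbb ZD\to\mathbb Z[D/L])$. This module is induced from the augmentation ideal of $L$. Induction is exact and preserves free modules and supports, so it does not increase $w$.

**Step 1: reduction.** It suffices to prove that $w(\mathfrak a_D/\mathfrak a_K)\le0$. Indeed, over $J\cup\{q\}$ the augmentation ideal has a submodule generated by that of $K$. This submodule is resolved with unchanged supports, so it has $w\le1$. The quotient vanishes at $I\subset J$, and equals $(\mathfrak a_D/\mathfrak a_K)^I$ at $I\cup\{q\}$. It is resolved by adding $q$ to every support in a resolution of $\mathfrak a_D/\mathfrak a_K$, so it too will have $w\le1$.

Let $R_e$, $R_p$ and $R$ be the kernels of the natural surjections
$$\mathfrak a_{L_e}\to \mathfrak a_{K_e}/\mathfrak a_K,\qquad \bigoplus_{e\in \mathrm{St}(p)}\mathfrak a_{L_e}\to \mathfrak a_{K_p}/\mathfrak a_K,\qquad \bigoplus_e\mathfrak a_{L_e}\to \mathfrak a_{D_0}/\mathfrak a_K .$$

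**Step 2: the local kernels.** A tensor power of $P$ is a free resolution over the corresponding direct power of $K$. The support of a product of generators is the union of their supports. Hence $\mathfrak a_K$, $\mathfrak a_{L_e}$ and $\mathfrak a_{K_e}$ have $w\le1$, and it follows that $w(R_e)\le3$.

The positive-degree part of $P^{\otimes \mathrm{St}(p)}$, induced to $D$, resolves $\mathfrak a_{K_p}$. The generators with exactly one factor of positive degree span a subcomplex, which resolves $\bigoplus_{e\in \mathrm{St}(p)}\mathfrak a_{L_e}$. The quotient complex begins in total degree 2 and resolves
$$R'_p=\ker\Big(\bigoplus_{e\in \mathrm{St}(p)}\mathfrak a_{L_e}\to\mathfrak a_{K_p}\Big).$$
Its generators have at least two factors of positive degree, so in total degree $d$ their supports have size at most $2d-2=2(d-2)+2$. Thus $w(R'_p)\le2$. Since $R_p/R'_p\cong\mathfrak a_K$, we get $w(R_p)\le2$.

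**Step 3: the global kernel.** There is an exact sequence
$$0\to\bigoplus_e\mathfrak a_{K_e}/\mathfrak a_K\to\bigoplus_p\mathfrak a_{K_p}/\mathfrak a_K\to\mathfrak a_{D_0}/\mathfrak a_K\to0.$$
To see this, let $C$ be the augmented chain complex of the cone on $\Theta$. The exact complex $\mathbb ZD\otimes C$ maps onto the augmented chain complex of $X$, induced to $D$, which is also exact. So the kernel is exact. Its quotient by the exact subcomplex $\mathfrak a_K\otimes C$ is the displayed sequence.

The exact sequence
$$0\to\bigoplus_e\mathfrak a_{L_e}\to\bigoplus_p\bigoplus_{e\in \mathrm{St}(p)}\mathfrak a_{L_e}\to\bigoplus_e\mathfrak a_{L_e}\to0$$
maps onto the previous one. Taking kernels gives $0\to\bigoplus R_e\to\bigoplus R_p\to R\to0$. Therefore $w(R)\le2$.

**Step 4: the stable letters.** Since $K$ and the $t_e$ generate $D$, the map
$$\mu\colon\bigoplus_e\mathbb ZD\to\mathfrak a_D/\mathfrak a_K,\qquad (z_e)\mapsto\sum_e z_e(1-t_e)$$
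is onto. The boundary map $\bigoplus\mathbb Z[D/L_e]\to\mathbb Z[D/D_0]$ of the Bass–Serre tree is injective, so $\ker\mu\subset\bigoplus\mathfrak a_{L_e}$. On this submodule $\mu$ is summation, because $\mathfrak a_{L_e}t_e\subset\mathfrak a_K$. Hence $\ker\mu=R$. The domain of $\mu$ is free with empty supports, so $w(\mathfrak a_D/\mathfrak a_K)\le0$. ∎

**3.3 The Proof of Theorem 3.1** The given set generates because $F$ is transitive on $Q$.

Suppose that $H$ is finitely presented. Start with a finite presentation of $H\times F$, adjoin the $t_{e,1/2}$, and require them to commute with a finite generating set of the stabilizer of $1/2$ in $F$. This defines all the $t_{e,q}$, together with the action of $F$ on them. Each relation $(*)$ involves at most three levels, so these relations fall into finitely many $F$-orbits. Adding one from each orbit gives a finite presentation of $E(H)$.

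In any word in the generators, the $F$-letters can be moved to the right at the cost of changing the levels of stable letters. What remains is a word in the generators of some $H^I$, followed by an element of $F$. Applying 2.4(2) $|I|$ times reduces the word problem of $E(H)$ to those of $H$ and $F$. If the word represents $h\in H$, then 2.4(1) lets us remove the levels one at a time, starting with the highest. So $h$ is the product of a subsequence of the original $\mathcal A$-letters, and the embedding is isometric.

Finally, fix $n\ge1$. For $J\subset Q$ let $\mathcal P_J$ be the poset of subsets $I\subset J$ with $n\le|I|\le2n$. Let $\mathcal C_J$ be the order complex of the poset of pairs $(I,gH^I)$ with $I\in\mathcal P_J$ and $g\in H^J$, ordered by inclusion in both coordinates. Suppose that $2n<|J|<\infty$, take $P$ from (3.2), and form the double complex
$$B_{k,d}=\bigoplus_{I_0<\dots<I_k\text{ in }\mathcal P_J}\mathbb ZH^J\otimes_{H^{I_0}}P_d^{I_0}.$$
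For fixed $k$ this resolves the $k$-chains of $\mathcal C_J$, so its total homology is $H_*(\mathcal C_J)$.

For fixed $d$ it is a direct sum, over the generators of $P_d$, of complexes $\mathbb ZH^J\otimes C_*(\mathcal P_J^S)$. Here $S$ is the support of the generator and $\mathcal P_J^S=\{I\in\mathcal P_J\mid I\supset S\}$. If $d\le n$ then $|S|\le2n$, and $\mathcal P_J^S$ is $(n-1)$-connected. Indeed, it has a least element if $|S|\ge n$. Otherwise it consists of $n+1$ consecutive ranks of a Boolean lattice, so it is shellable of dimension $n$ [Bj].

It follows that below degree $n$ the total homology is that of $P^J$. So $\mathcal C_J$ has no reduced homology below degree $n$, and neither does the directed union $\mathcal C_Q$.

The group $E(H)$ acts on $\mathcal C_Q$ with finitely many orbits of simplices. The stabilizer of a simplex lying over $I_0<\dots<I_k$ is isomorphic to $H^{I_0}\times F^{|I_k|+1}$. Since $|I_0|\ge n$, it has type $FP_n$ by 2.4(4). By (1.1), $E(H)$ has type $FP_n$, and $n$ was arbitrary. ∎

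## 4 Highly transitive actions

An action on a countably infinite set $S$ is *oligomorphic* if there are finitely many orbits on $S^k$ for every $k$. We say that an action has *type $FP_n$* if it is faithful and oligomorphic, and the pointwise stabilizer of every finite set, including the empty set, has type $FP_n$. Actions of type $F_n$ are defined in the same way.

**4.1 Theorem** *Every finitely generated group $H$ embeds in a group $\Gamma$ that has a highly transitive action of type $FP_\infty$.*

Two ideas here are taken from [O2]: we let an ascending HNN extension act on a direct limit of sets, and we play the primes 2 and 3 against each other. The ring constructed there from a solution to the word problem is replaced by the finitely supported sets familiar from Fraenkel–Mostowski set theory.

**4.2 Full endomorphisms** Let $Y$ be a countably infinite set, and let $\Sigma=\mathrm{Sym}(Y)$. A subgroup of $\Sigma$ is *open* if it contains the pointwise stabilizer of a finite set. Each such stabilizer has finitely many double cosets, so there are only countably many open subgroups.

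Call a $\Sigma$-set *admissible* if it is countable and has open point stabilizers. Call it *full* if, in addition, it has infinitely many orbits isomorphic to $\Sigma/O$ for every open subgroup $O$. Full sets exist, and any two are isomorphic. An admissible set containing a full set is full. In particular, if $W$ is full, then so are its finite powers and the vector spaces $\mathbb F_p[W]$ with basis $W$.

An endomorphism $\phi$ of $\Sigma$ makes $Y$ into a $\Sigma$-set $Y_\phi$. We call $\phi$ *full* if $Y_\phi$ is full. Any two full endomorphisms differ by an inner automorphism. If $\phi$ is full, then $Y_\phi$ has infinitely many fixed points. It also contains a copy of the standard $\Sigma$-set $Y$, so $\phi$ is injective. If $\phi$ and $\psi$ are full, then $Y_{\phi\psi}$ is admissible and contains a copy of $Y_\psi$, so $\phi\psi$ is full.

Fix a full set $W$ and a bijection of sets $Y\cong W^4$. For non-empty $a\subset\{1,2,3,4\}$, let $\phi_a(g)$ act as $g$ on the coordinates in $a$ and trivially on the others. Each $\phi_a$ is full, and is the pointwise product of the $\phi_i$ with $i\in a$, whose images commute.

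**4.3 Lemma** *There is a finite set $\mathcal E\subset\Sigma$ with the following property. Let $U\subset\Sigma$ be a subgroup containing $\mathcal E$, let $x_1,\dots,x_4$ be elements of a $\mathbb ZU$-module, and put $x_a=\sum_{i\in a}x_i$. Suppose that $gx_a=x_b$ whenever $g\in U$ satisfies $g\phi_ag^{-1}=\phi_b$. Then every $x_i$ is zero.*

**Proof** Let $p\in\{2,3\}$, and let $a,b,c$ be disjoint non-empty sets of coordinates. Identify each of $W^a$, $W^b$, $W^c$ equivariantly with $\mathbb F_p[W]$. Let $e_{ab}\in\Sigma$ add the $b$-component to the $a$-component, and define the other five elementary permutations similarly. Let $\mathcal E$ consist of these permutations, for all choices of $p,a,b,c$.

The element $e_{ab}$ centralizes the images of $\phi_{a\cup b}$ and $\phi_c$, so it fixes $x_a+x_b$ and $x_c$. Put
$$y=(e_{ab}-1)x_a=-(e_{ab}-1)x_b .$$
Both $e_{cb}$ and $e_{ac}$ commute with $e_{ab}$. The first fixes $x_a$ and the second fixes $x_b$, so both fix $y$. Their commutator is $e_{ab}^{\pm1}$, so $e_{ab}$ fixes $y$. Therefore $py=(e_{ab}^p-1)x_a=0$.

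Thus $e_{ab}$ fixes $px_a$ and $px_b$, and by symmetry so does $e_{ba}$. But $e_{ab}e_{ba}^{-1}e_{ab}$ conjugates $\phi_a$ to $\phi_b$, so $px_a=px_b$. As this holds for both primes, $x_a=x_b$.

Taking $a,b,c$ to be singletons shows that all the $x_i$ are equal. Taking $a=\{1\}$ and $b=\{2,3\}$ then gives $x_1=2x_1$. ∎

**4.4 The Proof of Theorem 4.1** Regard $H$ as a subgroup of $\Sigma$.

**Step 1: preliminary choices.** Choose a full endomorphism $f$ and an injection $j\colon Y\to Y$ with $j(gy)=f(g)j(y)$. After conjugating $f$ and adjusting $j$ accordingly, we may assume that $j$ fixes a point $y_0$. Choose $c,c_i\in\Sigma$ with $f^2=cfc^{-1}$ and $\phi_i=c_ifc_i^{-1}$.

Let $R_1,R_2$ be disjoint infinite sets of fixed points of $f(\Sigma)$, and list the remaining points of $Y$ as $y_0,y_1,\dots$. Let $b\colon Y\to Y\smallsetminus\{y_0\}$ send $y_k$ to $y_{k+1}$ and fix $R_1\cup R_2$ pointwise. Conjugation by $b$ gives an isomorphism $\theta$ from $\Sigma$ to the stabilizer $\Sigma_{y_0}$. As in Houghton's groups, let $\sigma_i$ be an infinite cycle that agrees with $b$ off $R_i$ and maps $R_i$ onto $R_i\cup\{y_0\}$. Then
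$$\theta(g)=\sigma_ig\sigma_i^{-1}\quad\text{whenever $g$ fixes $R_i$ pointwise.}\tag{$**$}$$

Since $j(y_0)=y_0$, the endomorphism $f$ preserves $\Sigma_{y_0}$. Put $f'=\theta^{-1}f\theta$ and $j'=b^{-1}jb$. Every open subgroup of $\Sigma_{y_0}$ is open in $\Sigma$, so it occurs as a point stabilizer in infinitely many orbits of $Y_f$. Hence $f'$ is full. The complements of the orbits $j(Y)\subset Y_f$ and $j'(Y)\subset Y_{f'}$ are still full, so there exists $d\in\Sigma$ with
$$f'=dfd^{-1},\qquad j'=dj.$$

**Step 2: the base group.** The pointwise stabilizers of $R_1$ and $R_2$ generate $\Sigma$. This is a case of the lemma of [DNT] that $\mathrm{Sym}(A)$ and $\mathrm{Sym}(B)$ generate $\mathrm{Sym}(A\cup B)$ when $A$ and $B$ are countable and have infinite intersection.

We can therefore choose a finite set $\mathcal X$, each member of which fixes $R_1$ or $R_2$ pointwise, such that $\langle\mathcal X\rangle$ contains $H$, $\mathcal E$, $c$, $d$, the $c_i$, the $\sigma_i$, and the group $\mathrm{Fin}$ of finitary permutations. (The last requirement is met by including a transitive cycle and a suitable transposition.) Put
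$$U=\langle\mathcal X\cup f(\mathcal X)\rangle .$$
Since $f^2(\mathcal X)=cf(\mathcal X)c^{-1}$, we have $f(U)\subset U$. Consequently $\phi_i(U)\subset U$ for each $i$.

We claim that $\theta(U)=U_{y_0}$. Each generator $g\in\mathcal X\cup f(\mathcal X)$ fixes some $R_i$ pointwise, so $\theta(U)\subset U_{y_0}$ by $(**)$. Moreover, $\sigma_i^{-1}g\sigma_i$ moves at most one point of $R_i$. So it differs by a finitary permutation from some $g'\in U$ that fixes $R_i$ pointwise, and $(**)$ gives $g\in\mathrm{Fin}\cdot\theta(g')$. Thus $U=\mathrm{Fin}\cdot\theta(U)$. The finitary permutations fixing $y_0$ form the group $\theta(\mathrm{Fin})$, and the claim follows.

**Step 3: the action.** Let
$$\Gamma=\langle U,\tau\mid\tau u\tau^{-1}=f(u)\ \ (u\in U)\rangle.$$
Every element of $\Gamma$ has the form $\tau^{-k}u\tau^l$ with $k,l\ge0$. Let $S$ be the direct limit of $Y\xrightarrow{j}Y\xrightarrow{j}\cdots$. This is the $\Gamma$-set $S=\bigcup_k\tau^{-k}Y$ in which $U$ acts on $Y$ as given and $\tau|_Y=j$.

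The action is transitive because $U$ is transitive on $Y$. It is also faithful. Indeed, if $\tau^{-k}u\tau^l$ acts trivially, then $\tau^{k-l}Y=uY=Y$. Since $j$ is not onto, this forces $k=l$, and then $u=1$.

Since $\tau$ fixes $y_0$, the stabilizer $\Gamma_{y_0}$ consists of the elements $\tau^{-k}u\tau^l$ with $u\in U_{y_0}$. So its action on $S\smallsetminus\{y_0\}$ is obtained by applying the construction above to $U_{y_0}$ and the restrictions of $f$ and $j$. By Step 2, $b$ identifies these data with $(U,f',j')=(U,dfd^{-1},dj)$. The latter data yield $(\Gamma,S)$ again, with $d\tau$ as stable letter.

Thus $(\Gamma_{y_0},S\smallsetminus\{y_0\})$ is isomorphic to $(\Gamma,S)$ as a permutation group. By induction, the action is highly transitive, and the pointwise stabilizer of every finite set is isomorphic to $\Gamma$.

**Step 4: finiteness.** Define $\beta\colon\Gamma\to U$ by $\beta|_U=f$ and $\beta(\tau)=c$. This is a homomorphism because $f^2=cfc^{-1}$. Its kernel meets the normal subgroup $\bigcup_k\tau^{-k}U\tau^k$ trivially, and so centralizes it. A non-trivial kernel would contain an element $u\tau^m$ with $m>0$, and then $f^m$ would be an inner automorphism of $U$. This is impossible, since $U$ is transitive while $f(U)$ has fixed points. So $\beta$ is injective.

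The group $\Gamma$ is finitely generated. Suppose that it has type $FP_n$, and regard the $\phi_i\beta$ as endomorphisms of $\Gamma$. By 1.3(3) and 1.3(4), the classes $x_i=[\phi_i\beta]$ satisfy the hypothesis of (4.3), so they vanish. The injective endomorphism $\psi=f\beta$ is conjugate to $\phi_1\beta$, so $[\psi]=0$.

Let $\Gamma'=\langle\Gamma,s\mid sgs^{-1}=\psi(g)\ (g\in\Gamma)\rangle$, which has type $FP_n$. The inclusion $\iota\colon\Gamma\to\Gamma'$ satisfies $s[\iota]=[\iota\psi]=0$. By 1.3(5) and 1.3(2), $\Gamma'$ has type $FP_{n+1}$. (This deduction is the degree-raising theorem of [BM].)

Since $s\Gamma s^{-1}\subset U$, the group $\Gamma'$ is generated by $U$ and $s$. It is therefore the ascending HNN extension of $U$ along $\psi|_U=f^2=cfc^{-1}$, which is isomorphic to $\Gamma$. Thus $\Gamma$ has type $FP_{n+1}$, and by induction it has type $FP_\infty$. ∎

## 5 The proof of Theorem A

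**5.1 Twisted Brin–Thompson groups** Let $\Lambda$ act faithfully on a countable set $S$, and let $\mathfrak C=\{0,1\}^{\mathbb N}$. Then $\Lambda$ acts on $\mathfrak C^S$ by permuting coordinates. A *brick* $B\subset\mathfrak C^S$ is specified by prescribing finite prefixes in finitely many coordinates. Inserting these prefixes gives a homeomorphism $h_B\colon\mathfrak C^S\to B$.

The group $\mathcal V(\Lambda)$, written $SV_\Lambda$ in [BZ], consists of the homeomorphisms $g$ of $\mathfrak C^S$ that have the form $h_{B'}\gamma h_B^{-1}$, with $\gamma\in\Lambda$, on each brick $B$ of some finite partition. It contains $\Lambda$. For $\kappa\in B$, the *twist* $\gamma_\kappa(g)=\gamma$ is well defined, and
$$\gamma_\kappa(gg')=\gamma_{g'\kappa}(g)\,\gamma_\kappa(g').$$

Belk and Zaremsky prove that $\mathcal V(\Lambda)$ is simple, and that it has type $F_n$ if the action does [BZ, Theorems 3.4 and D]. The corresponding statement for $FP_n$ follows from the same work. For any faithful oligomorphic action, they construct cocompact $\mathcal V(\Lambda)$-complexes of arbitrarily high connectivity [BZ, Sections 5–7]. The cell stabilizers are commensurable with finite products of stabilizers in $\Lambda$ of finite, possibly empty, subsets of $S$ [BZ, Proposition 6.5]. So (1.1) applies.

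They also use the twist to show that $\Lambda$ is undistorted in $\mathcal V(\Lambda)$. That does not help with a subgroup $H$ which is already distorted in $\Lambda$. We deal with this by changing the permutation group so that $H$ becomes a retract. The device was suggested by the germ extensions of [BHM].

**5.2 Theorem** *Let $\Gamma$ have an action of type $FP_\infty$, and let $H\subset\Gamma$ be a subgroup with finite generating set $\mathcal A$. Then $H$ lies in a finitely generated simple group $\widehat H$ with the following properties.*

1. *For a suitable finite generating set of $\widehat H$, the inclusion is isometric and there is a $1$-Lipschitz retraction $\widehat H\to H$.*
2. *If $H$ has type $FP_n$, where $n\le\infty$, then so does $\widehat H$.*
3. *If the action has type $F_\infty$ and $H$ has type $F_n$, then $\widehat H$ has type $F_n$.*

**Proof** Let $S$ be the set on which $\Gamma$ acts, and let $N=(\bigoplus_Q\Gamma)\rtimes F$. This wreath product has type $FP_\infty$, and is finitely presented if $\Gamma$ is [BCK], [C]. (One can also repeat (3.3) with $\Gamma^I$ in place of $H^I$, using tensor powers of a resolution in place of (3.2).) The natural action of $N$ on $S\times Q$ is oligomorphic.

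Let $H$ act on $N$ by conjugating all the copies of $\Gamma$ simultaneously and centralizing $F$. Put $\Lambda=N\rtimes H$, and let $r\colon\Lambda\to H$ be the retraction. The rule $h(s,q)=(hs,q)$ extends the action of $N$ to $\Lambda$.

This action is faithful. An element $\lambda$ acting trivially has trivial $F$-component, and acts as $r(\lambda)$ on all but finitely many of the sets $S\times\{q\}$. So $r(\lambda)=1$, and $N$ itself acts faithfully.

Let $A\subset S\times Q$ be finite, with projection $I\subset Q$ and fibres $A_q$. Its pointwise stabilizer in $N$ is
$$N_A\cong\prod_{q\in I}\Gamma_{A_q}\times N^{|I|+1}.$$
The action of any $h\in H$ on $S\times I$ can be cancelled by an element of $N$. So there is an exact sequence
$$1\to N_A\to\Lambda_A\to H\to1.$$
Hence the action of $\Lambda$ has type $FP_n$ in case (2), and type $F_n$ in case (3). By (5.1), the group $\widehat H=\mathcal V(\Lambda)$ is simple and finitely generated, and satisfies (2) and (3).

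Let $\mathcal T$ be the set of $g\in\widehat H$ such that $r(\gamma_\kappa(g))\in\mathcal A^{\pm1}\cup\{1\}$ for all $\kappa$. It is closed under inversion. Every element of $\widehat H$ is the product of an element with trivial twists and of elements $h_B\gamma h_B^{-1}$ supported on single bricks. Since $N\cup\mathcal A$ generates $\Lambda$, it follows that $\mathcal T$ generates $\widehat H$. Choose a finite generating set $\mathcal B$ with $\mathcal A\subset\mathcal B\subset\mathcal T$.

Fix $\kappa$, and put $\rho(g)=r(\gamma_\kappa(g^{-1}))^{-1}$. Then $\rho$ is the identity on $H$. For $b\in\mathcal B$, the formula for the twist of a product gives $\rho(g)^{-1}\rho(gb)\in\mathcal A^{\pm1}\cup\{1\}$. This proves (1). ∎

**5.3 The Proof of Theorem A** By (3.1), $G$ embeds isometrically in $E(G)$, which has type $FP_\infty$. By (4.1), $E(G)$ lies in a group with an action of type $FP_\infty$. By (5.2), $E(G)$ then embeds isometrically in a simple group of type $FP_\infty$. ∎

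## 6 The finitely presented case

Every finitely generated, recursively presented group $G$ is a quasi-isometrically embedded subgroup of a finitely presented group [Ol]. If $G$ has solvable word problem, the larger group can be chosen to have solvable word problem as well [BORS], [OS]. A form of Higman's rope trick [H] removes the multiplicative constant.

**6.1 Proposition** *Every finitely generated, recursively presented group $G$ embeds isometrically in a finitely presented group $H$. If $G$ has solvable word problem, one can arrange that $H$ does too.*

**Proof** Let $g\mapsto\bar g$ be an embedding in a finitely presented group $B$ as above, so that $|g|_{\mathcal A}\le C|\bar g|_B$ for some integer $C$. Replace each generator of $B$ by $C$ new generators whose product it is. This replaces $B$ by its free product with a free group. The new Cayley graph is a tree-like union of subdivided copies of the old one, so the lengths of elements of the old group are multiplied by $C$. We may therefore assume that $|g|_{\mathcal A}\le|\bar g|_B$. Define
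$$H=\langle B\times G,\ s\mid s(\bar g,1)s^{-1}=(\bar g,g)\ \ (g\in G)\rangle .$$

Consider the relations of $B$, the commutators of its generators with $\mathcal A$, and the relations $s\bar as^{-1}=\bar aa$ for $a\in\mathcal A$. They imply that $s\bar ws^{-1}=\bar ww$ for every word $w$ over $\mathcal A$. If $w=1$ in $G$, then $\bar w=1$ in $B$, so they imply $w=1$. Hence $H$ is finitely presented.

The function $\ell(x,g)=\max\{|x|_B,|g|_{\mathcal A}\}$ is subadditive on $B\times G$, is at most 1 on the generators, and satisfies $\ell(\bar g,1)=\ell(\bar g,g)$. So Britton reductions do not increase the sum of $\ell$ over the syllables of a word. It follows that a word representing $(1,g)$ has length at least $|g|_{\mathcal A}$. Thus $1\times G$ is isometrically embedded.

If $B$ has solvable word problem, the inequality $|g|_{\mathcal A}\le|\bar g|_B$ lets us decide membership in the two associated subgroups and compute the isomorphism between them. Britton's Lemma then solves the word problem in $H$. ∎

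The following result is the main step in OpenAI's construction of simple overgroups of type $F_\infty$.

**6.2 Theorem** [O2, Sections 1.1 and 4] *Every finitely generated group with solvable word problem embeds in a group of type $F_\infty$ that acts faithfully and highly transitively on a countably infinite set, in such a way that the pointwise stabilizers of finite sets have type $F_\infty$.*

**6.3 The Proof of Theorem B** By (6.1), $G$ embeds isometrically in a finitely presented group $H$ with solvable word problem. By (3.1), $H$ embeds isometrically in $E(H)$, which has type $F_\infty$ and solvable word problem. By (6.2), $E(H)$ lies in a group with an action of type $F_\infty$. Now apply (5.2) to $E(H)$. ∎

**6.4 The Proof of Theorem C** By (6.1) and (3.1), $G$ embeds isometrically in a group $E$ of type $F_\infty$, with generators $b_1,\dots,b_m$ say. We remove the finite quotients by the method of [B, 4.5].

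In $E*\langle z\rangle$ put $z_0=z$ and $z_i=b_iz$, and take the $b_i$ and the $z_i$ as generators. The retractions onto $E$ and $\langle z\rangle$ show that $E$ and each $\langle z_i\rangle$ are isometrically embedded.

Thompson's group $T$ is infinite, simple and of type $F_\infty$ [Br], [CFP]. Its three standard generators have all slopes in $\{1/2,1,2\}$, and one of them, $x$, fixes $0$ and has right-hand slope $1/2$ there. By the chain rule, $\langle x\rangle$ is isometrically embedded in $T$.

For each $i$, amalgamate a copy of $T$ with $E*\langle z\rangle$ by identifying $x$ with $z_i$. The resulting group $\widehat G$ has type $F_\infty$. It is an isometric amalgam in the sense of [B, 1.3], so it contains $E$ isometrically. The $z_i$ generate $E*\langle z\rangle$, so $\widehat G$ is generated by the copies of $T$. Each copy has trivial image in every finite group, and therefore so does $\widehat G$. ∎

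**6.5 Remark** The properties $FP_n$ and $F_n$ pass to Lipschitz retracts [A]. So (4.1) and (5.2) show that every finitely generated group is a Lipschitz retract of a simple group with exactly the same properties $FP_n$. If the word problem is solvable, then (6.2) lets us match the properties $F_n$ as well. For groups that are linear over $\mathbb Q$, this was proved by Llosa Isenrich, Schesler and Wu [LSW].

## References

[A] **J M Alonso**, *Finiteness conditions on groups and quasi-isometries*, J. Pure Appl. Algebra 95 (1994) 121–129

[BCK] **L Bartholdi, Y de Cornulier, D H Kochloukova**, *Homological finiteness properties of wreath products*, Q. J. Math. 66 (2015) 437–457

[BM] **L Bartholdi, R Mikhailov**, *Every countable group embeds in a group of type $FP_n$*, arXiv:2609.37562

[BDH] **G Baumslag, E Dyer, A Heller**, *The topology of discrete groups*, J. Pure Appl. Algebra 16 (1980) 1–47

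[BHM] **J Belk, J Hyde, F Matucci**, *Finite germ extensions*, preprint (2024)

[BZ] **J Belk, M C B Zaremsky**, *Twisted Brin–Thompson groups*, Geom. Topol. 26 (2022) 1189–1223

[BORS] **J-C Birget, A Yu Ol'shanskii, E Rips, M V Sapir**, *Isoperimetric functions of groups and computational complexity of the word problem*, Ann. of Math. 156 (2002) 467–518

[Bj] **A Björner**, *Shellable and Cohen–Macaulay partially ordered sets*, Trans. Amer. Math. Soc. 260 (1980) 159–183

[BHi] **W W Boone, G Higman**, *An algebraic characterization of groups with soluble word problem*, J. Austral. Math. Soc. 18 (1974) 41–53

[B] **M R Bridson**, *Controlled embeddings into groups that have no non-trivial finite quotients*, Geom. Topol. Monogr. 1 (1998) 99–116

[BH] **M R Bridson, A Haefliger**, *Metric spaces of non-positive curvature*, Springer (1999)

[Br] **K S Brown**, *Finiteness properties of groups*, J. Pure Appl. Algebra 44 (1987) 45–75

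[CFP] **J W Cannon, W J Floyd, W R Parry**, *Introductory notes on Richard Thompson's groups*, Enseign. Math. 42 (1996) 215–256

[C] **Y de Cornulier**, *Finitely presented wreath products and double coset decompositions*, Geom. Dedicata 122 (2006) 89–108

[DNT] **J D Dixon, P M Neumann, S Thomas**, *Subgroups of small index in infinite symmetric groups*, Bull. London Math. Soc. 18 (1986) 580–586

[G] **R J Greechie**, *Orthomodular lattices admitting no states*, J. Combin. Theory Ser. A 10 (1971) 119–132

[H] **G Higman**, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London Ser. A 262 (1961) 455–475

[L] **I J Leary**, *Subgroups of almost finitely presented groups*, Math. Ann. 372 (2018) 1383–1391

[LSW] **C Llosa Isenrich, E Schesler, X Wu**, *Infinitely presented simple groups separated by homological finiteness properties*, arXiv:2510.01952

[MW] **J P McCammond, D T Wise**, *Fans and ladders in small cancellation theory*, Proc. London Math. Soc. 84 (2002) 599–644

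[Ol] **A Yu Ol'shanskii**, *On subgroup distortion in finitely presented groups*, Sb. Math. 188 (1997) 1617–1664

[OS] **A Yu Ol'shanskii, M V Sapir**, *Length and area functions on groups and quasi-isometric Higman embeddings*, Internat. J. Algebra Comput. 11 (2001) 137–170

[O1] **OpenAI**, *Finite algebraic envelopes and the Boone–Higman conjecture*, preprint (September 2026), github.com/openai/math

[O2] **OpenAI**, *Simple $F_\infty$ overgroups of groups with decidable word problem*, preprint (September 2026), github.com/openai/math

[O3] **OpenAI**, *A universal group of type $F_\infty$*, preprint (September 2026), github.com/openai/math
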